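\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,mathtools,amssymb,mathrsfs,enumitem}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sh}{\mathscr S}
\newcommand{\Db}{\overline\Delta}
\newcommand{\id}{\operatorname{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Int}{\operatorname{int}}
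\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cont}{\operatorname{Cont}}

\title[The h-principle for holomorphic contact structures]
{The h-Principle for Holomorphic Contact\\
and Symplectic Structures on Stein Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a holomorphic geometric structure with entire local
models, given near a compact convex set in $\C^n$, becomes the
restriction of an entire structure after an arbitrarily small change
of coordinates. This solves Forstneri\v{c}'s approximation problem for
holomorphic contact forms, with parameters, and the corresponding
problem for foliations. Consequently, holomorphic contact structures
satisfy the parametric h-principle on every Stein manifold. We also
show that every nondegenerate $(2,0)$-form on a Stein manifold is
homotopic to a holomorphic symplectic form in any prescribed cohomology
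class. In particular, a Stein threefold is contact exactly when its
first Chern class is even, and a Stein fourfold is holomorphically
symplectic exactly when its first Chern class vanishes.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The h-principle reduces the existence of a geometric structure to a
question in homotopy theory. Gromov proved it for contact and symplectic
structures on open smooth manifolds~\cite{Gro69}; see
\cite{Gro86,EM02}. Stein manifolds are the natural holomorphic
counterpart of open manifolds. On them the principle holds for principal
bundles by Grauert's theorem~\cite{Gra58}, for sections of elliptic
bundles by Gromov's theorem~\cite{Gro89}, and for submersions to
Euclidean spaces of lower dimension by Forstneri\v{c}'s
theorem~\cite{F03}. For holomorphic contact structures,
Forstneri\v{c}~\cite{F20} obtained a solution on a Stein subdomain
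diffeotopic to the given manifold, and Giraldo and S\'anchez
Arellano~\cite{GS23} treated other open relations near a skeleton.
The passage to the whole manifold remained open. In the smooth theory
one compresses the manifold into a neighborhood of its skeleton, and
the Schwarz lemma forbids this in the holomorphic theory.
Forstneri\v{c} isolated the missing step as a question
\cite[Section~1]{F20}: can a holomorphic contact form near a compact
convex set in $\C^{2m+1}$, or a compact family of such forms, be
approximated by contact forms on $\C^{2m+1}$?

We answer this question affirmatively. The proof uses just one property
of contact forms, namely that each germ is isomorphic to the germ of an
entire one. We therefore work with an arbitrary class of structures
having this property.

Fix a compact Hausdorff space $P$ of parameters; the case of a single
point contains all the ideas. A \emph{map} on an open set
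$U\subset\C^n$ means a continuous family $\phi=(\phi_p)_{p\in P}$ of
holomorphic maps $U\to\C^n$. It is \emph{\'etale} if every $\phi_p$ is
locally biholomorphic. We write $\phi(K)=\bigcup_p\phi_p(K)$, and all
estimates are uniform in $p$.

\begin{definition}\label{def:darboux}
A \emph{Darboux sheaf} is a sheaf of sets $\Sh$ on $\C^n$ with pullback
operations $\phi^*:\Sh(V)\to\Sh(U)$ for \'etale maps $\phi:U\to V$,
functorial in $\phi$ and equal to restriction for inclusions, which has
the following property. For every $\sigma\in\Sh(U)$ and $z\in U$ there
are $\tau\in\Sh(\C^n)$ and an \'etale map $\psi$ near $z$ such that
$\sigma=\psi^*\tau$ near $z$. Sections of $\Sh$ are called
\emph{structures}, and elements of $\Sh(\C^n)$ are \emph{entire}.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\Sh$ be a Darboux sheaf and $\sigma$ a structure near a compact
convex set $K\subset\C^n$. There is a neighborhood $U$ of $K$ such that,
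for every $\epsilon>0$, there are an entire structure $\tau$ and an
\'etale map $\theta$ from $U$ to the domain of $\sigma$ with
\[
 \tau|_U=\theta^*\sigma,\qquad \sup_U|\theta-\id|<\epsilon.
\]
\end{theorem}

A holomorphic $1$-form $\alpha$ on a manifold of dimension $2m+1\geq3$
is a \emph{contact form} if $\alpha\wedge(d\alpha)^m$ has no zeros.
Continuous families of contact forms constitute a Darboux sheaf
(Lemma~\ref{lem:moser}), which gives the following answer to
Forstneri\v{c}'s question.

\begin{theorem}\label{thm:contact-runge}
Let $(\alpha_p)_{p\in P}$ be a continuous family of holomorphic contact
forms on a neighborhood of a compact convex set $K\subset\C^{2m+1}$.
It can be approximated uniformly on $P\times K$ by continuous families
of holomorphic contact forms on $\C^{2m+1}$. If $Q\subset P$ is closed
and $(\alpha_p)_{p\in Q}$ is a continuous family of contact forms on
$\C^{2m+1}$, these forms can be kept fixed.
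\end{theorem}

\subsection*{Geometric applications}
Let $X$ have dimension $2m+1\geq3$ and let $L\to X$ be a holomorphic
line bundle. Write $\Cont_{\rm hol}(X,L)$ for the space of holomorphic
contact forms with values in $L$. Following \cite{F20}, let
$\Cont_{\rm for}(X,L)$ consist of pairs $(\alpha,\beta)$, where $\alpha$
is a smooth $L$-valued $(1,0)$-form, $\beta$ is a smooth $L$-valued
$(2,0)$-form on $\ker\alpha$, and $\alpha\wedge\beta^m$ has no zeros.

\begin{theorem}\label{thm:contact}
If $X$ is Stein, the inclusion
\[
 \Cont_{\rm hol}(X,L)\longrightarrow\Cont_{\rm for}(X,L),\qquad
 \alpha\longmapsto(\alpha,d\alpha|_{\ker\alpha}),
\]
is a weak homotopy equivalence. In particular, every formal contact
structure is homotopic to a holomorphic contact structure on all of $X$.
\end{theorem}

Theorem~\ref{thm:contact} follows from
Theorem~\ref{thm:contact-runge} by the reduction in \cite{F20}, recalled
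in Section~\ref{sec:forms}. Section~\ref{sec:stein} gives a separate
proof that every formal contact distribution is homotopic to a
holomorphic one. The same proof gives the symplectic case.

\begin{theorem}\label{thm:symplectic}
Let $X$ be a Stein manifold of dimension $2m$, let $\omega$ be a
continuous $(2,0)$-form with $\omega^m$ nowhere zero, and let
$a\in H^2(X,\C)$. Then $\omega$ is homotopic, through nondegenerate
$(2,0)$-forms, to a holomorphic symplectic form on $X$ of class $a$.
\end{theorem}

In low dimensions the topological hypotheses involve only $c_1$.

\begin{corollary}\label{cor:low}
A Stein threefold $X$ carries a holomorphic contact structure if and only
if $c_1(X)\in2H^2(X,\Z)$. A Stein fourfold $X$ carries a holomorphic
symplectic form if and only if $c_1(X)=0$, and then it carries one in
every class of $H^2(X,\C)$.
\end{corollary}

Theorem~\ref{thm:main} does not require the structure to be defined by
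an open condition. It therefore also settles the approximation problem
for foliations, which is noted as open in \cite[Section~1]{F20}.

\begin{corollary}\label{cor:foliations}
Every nonsingular holomorphic foliation near a compact convex set
$K\subset\C^n$ can be approximated on $K$ by nonsingular holomorphic
foliations of $\C^n$. The approximants are conjugate to the given
foliation near $K$ by biholomorphisms close to the identity.
\end{corollary}

\subsection*{Relation to earlier work}
The central idea comes from the theorem of An, Du, Guo, Wang, and Xie
that a local approximation property characterizes Oka
manifolds~\cite{ADGWX}, whose proof builds on OpenAI's treatment of K3
surfaces~\cite{OAI26}. They change the source coordinates so that the
boundary fibers become thin, collapse a system of corridors by one scalar
function, and fill the remaining sectors using local information only.
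They then reach convex sets by induction across real faces. We follow
this plan. Our collapse is an exponential version of theirs
\cite[Section~5]{ADGWX}, and the dilations in Lemma~\ref{lem:face} and
Subsection~\ref{sec:relative} are taken from
\cite[Section~6]{ADGWX}.

Their gluing uses sprays of maps into a target manifold, and a correction
of that kind need not preserve a differential condition. What is added
here is a version of the construction in which every operation is
\'etale and every approximation is an exact conjugacy. The pieces can
then be joined by Forstneri\v{c}'s splitting lemma for biholomorphic
maps~\cite{F03}, which preserves any geometric structure. We also
replace the iterated polynomial automorphisms of \cite{ADGWX} by one
exponential shear for each variable. The passage across critical points
in Section~\ref{sec:stein} follows the method of \cite{F03,F20}.

\subsection*{How to read the proof}
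Section~\ref{sec:local} defines extension up to conjugacy, proves it
near a point, and gives the gluing lemma. Section~\ref{sec:boxes}, the
core of the paper, moves one face of a box outward.
Section~\ref{sec:convex} deduces Theorem~\ref{thm:main}.
Sections~\ref{sec:forms} and~\ref{sec:stein} contain the applications,
and Section~\ref{sec:conjectures} states two conjectures.

\section{Local extension and gluing}\label{sec:local}

\subsection{Extension up to conjugacy}
A Darboux sheaf $\Sh$ is fixed until the end of
Section~\ref{sec:convex}. We often use the following consequence of the
inverse function theorem and Cauchy's estimates. Let $\phi$ be \'etale
on $U$, and let $U'\Subset U$. If $\phi_1,\phi_2$ are sufficiently close
to $\phi$ on $U$, there is a unique map $\theta:U'\to U$ close to the
identity with
\begin{equation}\label{eq:inverse}
 \phi_1\circ\theta=\phi_2.
\end{equation}
It is \'etale and tends to the identity as $\phi_1,\phi_2\to\phi$.
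In particular, on slightly smaller sets, a map close to the identity is
injective and has an inverse close to the identity.

\begin{definition}\label{def:extends}
Let $K\subset L$ be compact sets and $\sigma$ a structure near $K$.
We say that $\sigma$ \emph{extends from $K$ to $L$} if there are open
sets $U\supset K$ and $V\supset L$ with the following property: for every
$\epsilon>0$ there are $\sigma'\in\Sh(V)$ and an \'etale map
$\gamma:U\to V$ such that
\[
 \gamma^*\sigma'=\sigma|_U,\qquad \sup_U|\gamma-\id|<\epsilon.
\]
We say that $\sigma$ is \emph{extendable on $K$} if a single bounded
$U\supset K$ has this property for all bounded open $V\supset\overline U$.
\end{definition}

\begin{remark}\label{rem:margins}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item Both properties pass to smaller compact sets. The first is
invariant under a biholomorphic change of coordinates near $L$. If
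$\sigma$ is extendable on $K$, it is extendable on a compact
neighborhood of $K$.
\item To prove that $\sigma$ extends from $K$ to $L$, it suffices to fix
compact neighborhoods $K^+\subset L^+$ of $K$ and $L$, and to construct
$\sigma'$ near $L^+$ and $\gamma$ near $K^+$, arbitrarily close to the
identity on $K^+$. The domains of $\sigma'$ and $\gamma$ may then
depend on the accuracy.
\item Extensions can be iterated. Since $V$ is independent of
$\epsilon$, the next step may be applied to $\sigma'$ on a fixed compact
neighborhood of $L$ in $V$. After shrinking $U$, this neighborhood
contains $\gamma(U)$ for small $\epsilon$, so the conjugacies compose.
\end{enumerate}
\end{remark}

\subsection{Gluing by a change of coordinates}
By a \emph{Cartan pair} we mean compact sets $A,B$ such that $A\cup B$
has a basis of Stein neighborhoods and
$\overline{A\setminus B}\cap\overline{B\setminus A}=\varnothing$.
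The next statement is \cite[Theorem~4.1]{F03}; see also
\cite[Theorem~9.7.1]{F17}.

\begin{lemma}\label{lem:splitting}
Let $(A,B)$ be a Cartan pair in a complex manifold and $W$ a neighborhood
of $A\cap B$. There are arbitrarily small neighborhoods $A'\supset A$
and $B'\supset B$, with $A'\cap B'\Subset W$, such that every injective
holomorphic map $\gamma$ on $W$ sufficiently close to the identity
satisfies
\[
 \gamma\circ\alpha=\beta\quad\text{on }A'\cap B'
\]
for some injective holomorphic maps $\alpha$ on $A'$ and $\beta$ on $B'$.
These maps depend continuously on $\gamma$ and tend to the identity
with $\gamma$.
\end{lemma}

\begin{lemma}\label{lem:gluing}
Let $(A,B)$ be a Cartan pair and $\sigma$ a structure near a compact
set $K$ with $A\cap B\subset K\subset A\cup B$. If $\sigma$ extends from
$K\cap A$ to $A$ and from $K\cap B$ to $B$, then it extends from $K$ to
$A\cup B$. In particular, a structure near $A$ which extends from
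$A\cap B$ to $B$ extends from $A$ to $A\cup B$.
\end{lemma}
\begin{proof}
Let $(\sigma_A,\gamma_A)$ and $(\sigma_B,\gamma_B)$ be the data from
Definition~\ref{def:extends}. Their domains are fixed. On a fixed
neighborhood $W$ of $A\cap B$, the map
$\gamma=\gamma_B\circ\gamma_A^{-1}$ is injective, is as close to the
identity as we wish, and satisfies $\gamma^*\sigma_B=\sigma_A$.
Apply Lemma~\ref{lem:splitting}, with $A'$ and $B'$ relatively compact
in the domains of $\sigma_A$ and $\sigma_B$. On $A'\cap B'$,
\[
 \beta^*\sigma_B=\alpha^*\gamma^*\sigma_B=\alpha^*\sigma_A,
\]
so these pullbacks define a structure $\sigma'$ on $A'\cup B'$.

The maps $\alpha^{-1}\circ\gamma_A$ and $\beta^{-1}\circ\gamma_B$ are
defined on fixed neighborhoods of $K\cap A$ and $K\cap B$. They agree
on a fixed neighborhood of $A\cap B$, because
$\beta^{-1}\circ\gamma=\alpha^{-1}$. Together they give a map near $K$,
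close to the identity, which pulls $\sigma'$ back to $\sigma$.
The last assertion is the case $K=A$.
\end{proof}

The size of $\sigma_B$ away from the overlap plays no role in this
proof. Only $\gamma$ has to be close to the identity.

\subsection{Extension near a point}

\begin{lemma}\label{lem:one-coordinate}
An \'etale map of the form $(z',z_n)\mapsto(z',f(z',z_n))$ on an open
polydisc is a locally uniform limit of entire \'etale maps.
\end{lemma}
\begin{proof}
Suppose the polydisc is centered at $0$. Write
$\partial f/\partial z_n=ce^g$, where $c=c_p\ne0$ and $g(0)=0$.
Let $g_\nu$ and $a_\nu$ be the Taylor polynomials of $g$ and $f(z',0)$.
Replace $f$ by
\[
 a_\nu(z')+c\int_0^{z_n}e^{g_\nu(z',t)}\,dt.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:pullback}
Let $\phi$ be an \'etale map on a neighborhood of a compact set $K$
which is a uniform limit there of entire \'etale maps. If $\sigma$ is
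extendable on $\phi(K)$, then $\phi^*\sigma$ is extendable on $K$.
\end{lemma}
\begin{proof}
Let $U\supset\phi(K)$ be as in Definition~\ref{def:extends}. Fix
neighborhoods $U'\Subset U''$ of $K$ with $\phi(U'')\Subset U$, on which
$\phi$ is such a limit. Let $V\supset\overline{U'}$ be bounded and open.
First choose an entire \'etale map $\phi_1$ close to $\phi$ on $U''$.
Then choose $\sigma'$ on a bounded open set containing
$\overline U\cup\phi_1(V)$, and $\gamma$ close to the identity on $U$,
with $\gamma^*\sigma'=\sigma$. By \eqref{eq:inverse} there is $\theta$
on $U'$, close to the identity, with
$\phi_1\circ\theta=\gamma\circ\phi$. Thus
$\phi_1^*\sigma'\in\Sh(V)$ and
$\theta^*(\phi_1^*\sigma')=\phi^*\sigma$.
\end{proof}

\begin{lemma}\label{lem:point}
Every structure is extendable on each point of its domain.
\end{lemma}
\begin{proof}
Write $\sigma=\psi^*\tau$ near the point, which we take to be $0$, with
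$\tau$ entire. After absorbing an affine map into $\tau$, we may assume
that $\psi(0)=0$ and $d\psi_0=\id$. Set
\[
 \Psi_j(z)=(\psi_1(z),\ldots,\psi_j(z),z_{j+1},\ldots,z_n),
 \qquad 0\leq j\leq n,
\]
where the subscripts denote components. Each $\Psi_j$ is invertible
near $0$, and $\Psi_j\circ\Psi_{j-1}^{-1}$ changes only the $j$th
coordinate. The composition of these $n$ maps is $\psi$.
By Lemma~\ref{lem:one-coordinate}, $\psi$ is a uniform limit of entire
\'etale maps near $0$. An entire structure is extendable on every
compact set, so Lemma~\ref{lem:pullback} applies.
\end{proof}

This is the only place in the proof of Theorem~\ref{thm:main} where the
local models are used.

\section{Extension across boxes}\label{sec:boxes}

Write $\Db_r=\{x\in\C:|x|\leq r\}$ and $\Db=\Db_1$. For fixed
$a\leq0\leq b$ and $T\geq0$, set
\[
 R_T=\{y\in\C:a\leq\re y\leq T,\ |\im y|\leq b\}.
\]

\begin{proposition}\label{prop:face}
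Let $0\leq k\leq n-1$, let $Z\subset\C^{n-1-k}$ be compact and convex,
and let $\sigma$ be a structure near $K=R_0\times\Db^k\times Z$.
Suppose that $\sigma$ is extendable on $\{\zeta\}\times Z$ for every
$\zeta\in R_0\times\Db^k$. Then $\sigma$ extends from $K$ to
$R_T\times\Db^k\times Z$ for every $T>0$.
\end{proposition}

We argue by induction on $k$. Each step moves one disc into the passive
factor $Z$, in coordinates where that disc has a very small image.

We begin with two reductions common to all $k$. The hypothesis persists
when the factors of $K$ are slightly enlarged. By
Remark~\ref{rem:margins}(b), it is therefore enough to construct
$\sigma'$ near $R_T\times\Db^k\times Z$ and $\gamma$ near $K$, with
$\gamma^*\sigma'=\sigma$ and $\gamma$ arbitrarily close to the identity
on $K$. Next, by compactness there is $0<\eta<\min(1,T/2)$ such that
\begin{equation}\label{eq:lebesgue}
 \begin{gathered}
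 \sigma\text{ is defined near, and extendable on, }\Pi\times Z\\
 \text{for every closed polydisc $\Pi$ of radius $5\eta$ centered in }
 R_0\times\Db^k.
 \end{gathered}
\end{equation}
Put $R'=\{y:a-\eta\leq\re y\leq T,\ |\im y|\leq b+\eta\}$.

\subsection{An \'etale collapse}

\begin{lemma}\label{lem:collapse}
The entire function
\[
 q(t)=t+\sum_{j=1}^\infty\frac{(-1)^je^{jt}}{j\cdot j!}
\]
has no critical points. There is a constant $c_0$ such that
\[
 \bigl|q(t)-\bigl(\min(\re t,0)+i\im t\bigr)\bigr|\leq c_0
\]
whenever $\re t\leq1$ or $\dist(\im t,2\pi\Z)\leq1$.
\end{lemma}
\begin{proof}
We have $q'(t)=\exp(-e^t)$ and $q(t+2\pi i)=q(t)+2\pi i$.
The series gives $|q(t)-t|\leq e^e$ for $\re t\leq1$.
If $|\im t|\leq1$, then $|q'(t)|\leq\exp(-e^{\re t}/2)$. Hence $q$ is
bounded on $\{\re t\geq0,\ |\im t|\leq1\}$. Translation by $2\pi i\Z$
gives the other half-strips.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:face} for $k=0$]
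For large $N$, set $t=N(y-\eta)$ and
\[
 h(y,w)=\bigl(\eta+q(t)/N,\ w\bigr).
\]
This is an entire \'etale map. Cover $R'$ by the compact sets
\begin{align*}
 A_0&=\{y\in R':\re t\leq1\ \text{ or }\ \dist(\im t,2\pi\Z)\leq1\},\\
 B_0&=\{y\in R':\re t\geq0\ \text{ and }\ \dist(\im t,2\pi\Z)\geq1/2\}.
\end{align*}
Then $A=A_0\times Z$ and $B=B_0\times Z$ form a Cartan pair with convex
union $R'\times Z$. The set $B_0$ is a finite disjoint union of closed
rectangles of height at most $2\pi/N$. Let $B_j$ be their products
with $Z$.

By Lemma~\ref{lem:collapse}, for $y\in A_0$ the first component of $h$
lies within $c_0/N$ of $\min(\re y,\eta)+i\im y$. The latter point lies
within $2\eta$ of $R_0$. Thus $h^*\sigma$ is defined near $A$ when $N$
is large. On $A\cap B_j$ we have $\re y\geq\eta$, so the first
component of $h$ has oscillation $O(1/N)$ there. By \eqref{eq:lebesgue}
and Lemma~\ref{lem:pullback}, $h^*\sigma$ is extendable on each
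$A\cap B_j$. Since the $B_j$ are disjoint, $h^*\sigma$ extends from
$A\cap B$ to $B$.

Lemma~\ref{lem:gluing} gives $\sigma'$ near $R'\times Z$ and a map
$\kappa$ near $A$, as close to the identity as we wish, with
$\kappa^*\sigma'=h^*\sigma$. As $N\to\infty$, the map $h$ tends to the
identity uniformly on $\{\re y<\eta\}$. Its near-identity inverse is
therefore defined near $K$ and maps $K$ into $A$. Take
$\gamma=\kappa\circ h^{-1}$, choosing first $N$ and then $\kappa$.
\end{proof}

\subsection{Exponential source coordinates}

\begin{proof}[Proof of Proposition~\ref{prop:face} for $k\geq1$]
Assume the result for $k-1$. Use coordinates $(y,x,v,w)$, where $x$ is
the first disc variable, $v\in\Db^{k-1}$, and $w\in Z$.

\smallskip\noindent\emph{Step 1: the shear.}
For large $d$, set
\[
 x'=x+e^{d(y-\eta)},\qquad h(y,x,v,w)=(y,x',v,w).
\]
Let $L=R'\times\Db_{1+\eta}\times\Db^{k-1}\times Z$, and consider the
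Cartan pair
\[
 A=L\cap\{|x'|\leq1+3\eta\},\qquad B=L\cap\{|x'|\geq1+2\eta\}.
\]
On $A$ we have $|e^{d(y-\eta)}|\leq6$, so
$\re y\leq\eta+(\log6)/d$. By \eqref{eq:lebesgue}, $h^*\sigma$ is
defined near $A$ for large $d$. We claim that it extends from
$A\cap B$ to $B$.

\smallskip\noindent\emph{Step 2: coordinates on the outer side.}
Where $|x|<|x'|$, put
\[
 s=y-\eta-\frac1d\Log\Bigl(1-\frac{x}{x'}\Bigr),
\]
using the principal logarithm. Since $e^{d(y-\eta)}=x'-x$, we have
$e^{ds}=x'$. The map $\Theta(y,x,v,w)=(s,x,v,w)$ is a biholomorphism
from $\{|x|<|x'|\}$ onto $\{|x|<|e^{ds}|\}$, with inverse given by
\begin{equation}\label{eq:y}
 y=Y(s,x)=\eta+s+\frac1d\Log(1-xe^{-ds}).
\end{equation}
If $|x|\leq1+\eta$ and $|e^{ds}|\geq1+2\eta$, this logarithm is bounded
by a constant depending only on $\eta$. Define rectangles
$S_0\subset S_1$ by $|\im s|\leq b+2\eta$ and, respectively,
\[
 \frac{\log(1+2\eta)}d\leq\re s\leq\frac{\log(1+3\eta)}d,
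 \qquad
 \frac{\log(1+2\eta)}d\leq\re s\leq T.
\]
With $G=\Db_{1+\eta}\times\Db^{k-1}\times Z$, for large $d$ we obtain
\begin{equation}\label{eq:inclusions}
 \Theta(A\cap B)\subset S_0\times G,\qquad
 \Theta(B)\subset S_1\times G.
\end{equation}
The inverse $\Theta^{-1}$ is defined near $S_1\times G$.

\smallskip\noindent\emph{Step 3: the $x$-disc has a small image.}
Set
\[
 \phi(s,x,v,w)=h\circ\Theta^{-1}(s,x,v,w)=\bigl(Y(s,x),e^{ds},v,w\bigr).
\]
Fix $s\in S_0$ and $v\in\Db^{k-1}$, and let
$E=\{s\}\times\Db_{1+\eta}\times\{v\}\times Z$.
On $E$, the second component of $\phi$ is constant, of modulus at most
$1+3\eta$. By \eqref{eq:y}, the first is within $O(1/d)$ of
$\eta+i\im s$, a point at distance less than $3\eta$ from $R_0$.
Thus, for large $d$ and all such $s,v$, the image $\phi(E)$ lies in one
of the sets $\Pi\times Z$ in \eqref{eq:lebesgue}.

In the first two variables, $\phi$ is the composition
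\[
 (s,x)\longmapsto(s,Y(s,x)),\qquad (s,y)\longmapsto(y,e^{ds}).
\]
The second map is entire and \'etale. The first is \'etale on a bidisc
containing $\{s\}\times\Db_{1+\eta}$, since
$\partial Y/\partial x=-1/(d(e^{ds}-x))$, so
Lemma~\ref{lem:one-coordinate} applies to it.
Lemma~\ref{lem:pullback} now shows that $\phi^*\sigma$ is extendable
on $E$.

\smallskip\noindent\emph{Step 4: induction and gluing.}
Apply the case $k-1$ to $\phi^*\sigma$, with active variable $s$, disc
variables $v$, and passive factor $\Db_{1+\eta}\times Z$. Step~3
verifies the hypothesis. Hence $\phi^*\sigma$ extends from
$S_0\times G$ to $S_1\times G$. Since $h^*\sigma=\Theta^*\phi^*\sigma$,
the inclusions \eqref{eq:inclusions} prove the claim in Step~1.

Lemma~\ref{lem:gluing} gives $\sigma'$ near $L$ and $\kappa$ near $A$,
arbitrarily close to the identity, with $\kappa^*\sigma'=h^*\sigma$.
On $K$, the shear $h^{-1}$ differs from the identity by at most
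$e^{-d\eta}$, and $h^{-1}(K)\subset A$ for large $d$.
Take $\gamma=\kappa\circ h^{-1}$, choosing first $d$ and then $\kappa$.
\end{proof}

\subsection{Boxes}
A \emph{box} is a product of closed planar rectangles with sides
parallel to the axes. A factor may degenerate to a segment or a point.

\begin{corollary}\label{cor:box}
Every structure near a box in $\C^n$ is extendable on that box.
\end{corollary}
\begin{proof}
Let $Q=Q_1\times\cdots\times Q_n$ be a box in the domain of $\sigma$.
For $j\geq2$, map a slightly larger open rectangle $Q_j'\supset Q_j$
conformally onto a disc of radius greater than one, so that $Q_j$ is
mapped into $\Db$. In these coordinates apply
Proposition~\ref{prop:face} with $k=n-1$ and $Z$ a point. Its hypothesis
holds by Lemma~\ref{lem:point}. Thus $\sigma$ extends from $Q$ to the box
obtained by moving the right side of $Q_1$ any prescribed distance.

Rotating and permuting the coordinates treats the other sides. By
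Remark~\ref{rem:margins}(c), after $4n$ steps we reach a box containing
any given bounded set. Starting from a fixed box which contains the
original one in its interior gives the fixed neighborhood required in
Definition~\ref{def:extends}.
\end{proof}

\section{From boxes to convex sets}\label{sec:convex}

For $0\leq r\leq n$, consider the following statement.
\begin{itemize}
\item[$(\mathsf E_r)$] If $C\subset\C^r$ is compact and convex and
$Q\subset\C^{n-r}$ is a box, every structure near $C\times Q$ is
extendable on $C\times Q$.
\end{itemize}
Corollary~\ref{cor:box} is $(\mathsf E_0)$. We show that
$(\mathsf E_{r-1})$ implies $(\mathsf E_r)$.

\subsection{Real faces}

\begin{lemma}\label{lem:face}
Assume $(\mathsf E_{r-1})$. If $F\subset i\R\times\C^{r-1}$ is compact
and convex and $Q$ is a box, every structure $\sigma$ near $F\times Q$
is extendable on $F\times Q$.
\end{lemma}
\begin{proof}
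For $r=1$ the set is a box, so let $r\geq2$. Write $t=\im z_1$, let
$F_t=\{w:(it,w)\in F\}$, and put
$F[t_0,t_1]=F\cap\{t_0\leq t\leq t_1\}$.
By $(\mathsf E_{r-1})$, with $z_1$ counted among the box variables,
$\sigma$ is extendable on every slice $\{it\}\times F_t\times Q$.
It is therefore extendable on $F[t_0,t_1]\times Q$ for all sufficiently
short intervals. It remains to join two adjacent intervals.

Suppose that $\sigma$ is extendable on $K_-=F[t_0,t_1]\times Q$ and on
$K_+=F[t_1,t_2]\times Q$, with neighborhoods $U_-$ and $U_+$ as in
Definition~\ref{def:extends}. Choose a compact convex neighborhood $C$
of $F_{t_1}$ with
\[
 \{it_1\}\times C\times Q\subset U_-\cap U_+.
\]
After a translation, $0\in\Int C$. For $t$ near $t_1$ we have
$F_t\subset\Int C$. Hence there is a continuous function
$\lambda\geq0$ on $[t_0,t_2]$ with $\lambda(t_1)=0$ and
$F_t\subset e^{\lambda(t)}\Int C$ for every $t$. Choose a polynomial $g$
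with $g(it_1)=0$ and $g(it)$ uniformly close to $\lambda(t)$.
The automorphism
\[
 \Phi(z_1,w,u)=(z_1,e^{g(z_1)}w,u)
\]
is the identity on $\{z_1=it_1\}$, and
$\Phi^{-1}(K_-\cup K_+)\subset G:=i[t_0,t_2]\times C\times Q$.
Extendability is invariant under automorphisms. Replacing all data by
their pullbacks under $\Phi$, we may assume that
$K_-\cup K_+\subset G$.

For small $\mu>0$, the sets $A=G\cap\{t\leq t_1+\mu\}$ and
$B=G\cap\{t\geq t_1-\mu\}$ form a Cartan pair with
$A\cap B\subset U_-\cap U_+$. Let $K=K_-\cup K_+\cup(A\cap B)$.
Then $K\cap A\subset U_-$ and $K\cap B\subset U_+$, so
Lemma~\ref{lem:gluing} shows that $\sigma$ extends from $K$ to $G$.
A slightly larger set of the same form as $G$ is covered by
$(\mathsf E_{r-1})$. By Remark~\ref{rem:margins}(c), $\sigma$ is
extendable on $K$.
\end{proof}

\subsection{Removing half-spaces}

\begin{proposition}\label{prop:convex}
Statement $(\mathsf E_r)$ holds for every $r\leq n$.
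\end{proposition}
\begin{proof}
Assume $(\mathsf E_{r-1})$. First let $D\subset\C^r$ be compact and
convex, and suppose that $D_-=D\cap\{\re z_1\leq0\}$ is nonempty and
different from $D$. We claim that every structure $\sigma$ near
$D_-\times Q$ extends from $D_-\times Q$ to $D\times Q$.
By Lemma~\ref{lem:face}, $\sigma$ is extendable on
$(D\cap\{\re z_1=0\})\times Q$. For small $\mu>0$, it is therefore
defined near the first of the sets
\[
 A=(D\cap\{\re z_1\leq\mu\})\times Q,\qquad
 B=(D\cap\{\re z_1\geq0\})\times Q,
\]
and is extendable on $A\cap B$. Lemma~\ref{lem:gluing} proves the claim.
A complex affine change of the first $r$ coordinates gives the same
conclusion for every closed real half-space of $\C^r$.

Now let $\sigma$ be a structure near $C\times Q$. Enlarge $Q$ slightly,
and choose a compact convex polytope $C'$ with $C\subset\Int C'$ such
that $\sigma$ is defined near $C'\times Q$. Write $C'$ as the
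intersection of a box $Q'\subset\C^r$ with finitely many half-spaces.
Remove these half-spaces one at a time by the claim. As in
Remark~\ref{rem:margins}(c), after each step we slightly enlarge the
boxes and the remaining half-spaces. We arrive at a structure near a box
containing $Q'\times Q$, and Corollary~\ref{cor:box} completes the
induction.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose compact convex sets $K_{-1},K_0,K_1,\ldots$ exhausting $\C^n$,
each in the interior of the next, such that $K\subset\Int K_{-1}$ and
$\sigma_0=\sigma$ is defined near $K_0$. By $(\mathsf E_n)$ we find,
inductively, structures $\sigma_{j+1}$ near $K_{j+1}$ and \'etale maps
$\gamma_j$ near $K_j$ with
\[
 \gamma_j^*\sigma_{j+1}=\sigma_j,\qquad
 \sup_{K_j}|\gamma_j-\id|<\epsilon_j.
\]
If the $\epsilon_j$ decrease sufficiently fast, the limits
$\Gamma_j=\lim_{l\to\infty}\gamma_l\circ\cdots\circ\gamma_j$ exist on
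$K_j$, and each has a near-identity inverse
$\theta_j:\Int K_{j-1}\to\Int K_j$.
The relation $\Gamma_{j+1}\circ\gamma_j=\Gamma_j$ gives
$\theta_{j+1}=\gamma_j\circ\theta_j$ on $\Int K_{j-1}$. Therefore
\[
 \theta_{j+1}^*\sigma_{j+1}=\theta_j^*\sigma_j
 \quad\text{on }\Int K_{j-1}.
\]
These structures define $\tau\in\Sh(\C^n)$. Take $U=\Int K_{-1}$ and
$\theta=\theta_0$, which is as close to the identity as desired.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:foliations}]
Let $P$ be a point. A nonsingular foliation is locally isomorphic to a
foliation of $\C^n$ by parallel affine subspaces, so foliations form a
Darboux sheaf. Apply Theorem~\ref{thm:main}. By Cauchy's estimates, the
tangent distributions converge on $K$ as $\theta\to\id$.
\end{proof}

\section{Contact forms on convex sets}\label{sec:forms}

\subsection{Local models with parameters}
We include Moser's argument~\cite{Mos65}, since we need the local models
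to depend continuously on an arbitrary compact parameter.

\begin{lemma}\label{lem:moser}
Continuous families of holomorphic contact forms constitute a Darboux
sheaf. So do continuous families of holomorphic symplectic forms.
\end{lemma}
\begin{proof}
Let $\alpha$ be a family of contact forms near $0\in\C^{2m+1}$.
Regard $\alpha(0)$ and $\Omega=d\alpha(0)$ as forms with constant
coefficients, and let $\iota$ be contraction with the Euler field.
Set $\tau=\alpha(0)+\frac12\iota\Omega$. Then $d\tau=\Omega$.
Since $\Omega^{m+1}=0$, we have $\iota\Omega\wedge\Omega^m=0$, so
$\tau\wedge(d\tau)^m=\alpha(0)\wedge\Omega^m$. Thus $\tau$ is an entire
family of contact forms.

Both $\mu=\alpha-\tau$ and $d\mu$ vanish at $0$. The forms
$\alpha_t=\tau+t\mu$, $0\leq t\leq1$, are therefore contact on a common
neighborhood of $0$. Let $\mathcal R_t$ be their Reeb fields. These are
transverse near $0$ to the hyperplane $\ker\alpha(0)$. Solve
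$\mathcal R_tH_t=-\mu(\mathcal R_t)$ with $H_t=0$ on that hyperplane,
and define $W_t\in\ker\alpha_t$ by
$W_t\lrcorner\, d\alpha_t=-\mu-dH_t$. The field
$V_t=H_t\mathcal R_t+W_t$ satisfies $\mathcal L_{V_t}\alpha_t=-\mu$.
Also $H_t$ and $dH_t$ vanish at $0$, so $V_t(0)=0$. Its flow exists near
$0$ up to time one, and the time-one map pulls $\alpha$ back to $\tau$.
Every step is continuous in $p$.

For symplectic forms, take $\tau=\omega(0)$. The radial homotopy formula
gives $\omega-\tau=d\mu$ with $\mu(0)=0$. Use the flow of the field
defined by $V_t\lrcorner\,(\tau+t\,d\mu)=-\mu$.
\end{proof}

\subsection{Approximation with fixed parameters}\label{sec:relative}

\begin{proof}[Proof of Theorem~\ref{thm:contact-runge}]
The first assertion follows from Theorem~\ref{thm:main} and
Lemma~\ref{lem:moser}. Cauchy's estimates give approximation of
derivatives as well.

For the second, enlarge $K$ slightly and assume $0\in\Int K$. It
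suffices to show that, for each $\lambda_0>1$, the family can be
$C^1$-approximated on $K$ by a family which is contact near
$\lambda_0K$ and is unchanged on $Q$. Repeating this step with rapidly
decreasing errors then gives the result.

By the Tietze theorem for maps into a Fr\'echet space, extend
$(\alpha_p)_{p\in Q}$ to a continuous family
$(\widetilde\alpha_p)_{p\in P}$ of entire $1$-forms. For $p$ near $Q$,
the form $\widetilde\alpha_p$ is contact on $\lambda_0K$ and is
$C^1$-close to $\alpha_p$ on $K$. The contact condition is open. After a
convex combination with a cutoff in $p$, we may thus assume that
$\alpha_p=\widetilde\alpha_p$, and that this form is contact on
$\lambda_0K$, for all $p$ in a neighborhood $Q_1$ of $Q$.

Choose a continuous $\lambda:P\to[1,\lambda_0]$, equal to $\lambda_0$ on
a neighborhood $Q_2$ of $Q$ and to $1$ outside a compact subset of
$Q_1$. Put $\delta_p(z)=\lambda(p)z$. The forms $\delta_p^*\alpha_p$ are
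contact on a common neighborhood of $K$. Approximate them on $K$ by
entire contact forms $\beta_p$, using the first assertion. Then
$\beta_p'=(\delta_p^{-1})^*\beta_p$ is $C^1$-close to $\alpha_p$ on
$\lambda(p)K$. This set contains $K$, and it equals $\lambda_0K$ for
$p\in Q_2$. If $\chi:P\to[0,1]$ is supported in $Q_2$ and equals $1$ on
$Q$, the family
$\chi(p)\widetilde\alpha_p+(1-\chi(p))\beta'_p$ has the required
properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contact}]
We use the following conditional theorem of
Forstneri\v{c}, stated in \cite[Section~1]{F20} and proved in that paper.
Suppose that continuous families of holomorphic contact forms near
compact convex sets in $\C^{2m+1}$, with parameter in a compact
Hausdorff space, can be approximated by such families on $\C^{2m+1}$.
Then, on every Stein manifold of dimension $2m+1$, the inclusion of
holomorphic into formal contact structures is a weak homotopy
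equivalence. Theorem~\ref{thm:contact-runge} supplies the hypothesis.
\end{proof}

\section{Existence on Stein manifolds}\label{sec:stein}

From now on $P$ is a point, and a \emph{structure} is either a
holomorphic symplectic form or a holomorphic contact distribution.
By Lemma~\ref{lem:moser}, each class gives a Darboux sheaf.
Definition~\ref{def:extends} and Lemma~\ref{lem:gluing} apply to these
structures on any complex manifold, with closeness measured by a fixed
distance.

A \emph{formal structure} is a continuous nondegenerate $(2,0)$-form in
the symplectic case. In the contact case it is a continuous complex
hyperplane bundle $\xi\subset TX$ together with a nondegenerate form
$\Lambda^2\xi\to TX/\xi$. In both cases it is a section of a fiber bundle
over $X$, and every structure determines a formal one.

\begin{proposition}\label{prop:existence}
Every formal structure on a Stein manifold $X$ is homotopic to a
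structure on $X$. In the symplectic case its class
$a\in H^2(X,\C)$ can be prescribed.
\end{proposition}

This includes Theorem~\ref{thm:symplectic}. The proof follows the next
two lemmas.

\subsection{The geometry of an exhaustion}
Choose a strongly plurisubharmonic Morse exhaustion $\rho$ of $X$, with
distinct critical values and in quadratic normal form near its critical
points. We use three standard facts.
\begin{enumerate}[label=\textup{(\Alph*)},leftmargin=*]
\item Let $D\subset D'$ be compact sublevel sets of a strongly
plurisubharmonic function with no critical points in
$D'\setminus\Int D$. Then $D'$ is obtained from $D$ by finitely many
steps $A\subset A\cup B$, where $(A,B)$ is a Cartan pair and $B$ lies in
a chart in which $A\cap B$ is convex
\cite{HL98}, \cite[Section~5.10]{F17}. Moreover, $D$ is a deformation
retract of $D'$.
\item Suppose that $0$ is a critical value of $\rho$, of index $k\geq1$.
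For small $c_0>0$ there are $0<c<c_0$, a disc $M$ attached along its
boundary to $K=\{\rho\leq-c\}$, and a strongly plurisubharmonic function
$\widetilde\rho$ with the following properties. In a holomorphic chart,
$M$ is a closed ball in $\R^k\times\{0\}$. The set $K\cup M$ is
holomorphically convex,
\[
 \{\rho\leq-c_0\}\subset\{\widetilde\rho\leq0\}\subset K\cup M,\qquad
 \{\rho\leq c_0\}\subset\{\widetilde\rho\leq2c_0\},
\]
the last set is compact, and $\widetilde\rho$ has no critical values in
$(0,2c_0]$ \cite[Section~6]{F03}, \cite[Sections~3.11 and~5.11]{F17}.
\item Let a smooth section of a holomorphic vector bundle near
$K\cup M$ be holomorphic near $K$ and $\bar\partial$-flat to infinite
order along $M$. Then it can be approximated, with its first
derivatives, uniformly on $K\cup M$ by sections holomorphic near
$K\cup M$ \cite{HW68}, \cite[Section~3.8]{F17}.
\end{enumerate}

Call a formal structure $\mathcal F$ on $X$ \emph{solved on} a compact
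set $D$ if, near $D$, it comes from a structure. In the symplectic case
we also require that structure to represent the restriction of $a$.

\begin{lemma}\label{lem:noncritical}
In the situation of \textup{(A)}, a formal structure solved on $D$ is
homotopic to one solved on $D'$, by a homotopy arbitrarily small on $D$.
\end{lemma}
\begin{proof}
Consider one step $A\subset A\cup B$, and a structure $\sigma$ near $A$.
By Proposition~\ref{prop:convex}, applied in the chart, $\sigma$ extends
from $A\cap B$ to $B$. By Lemma~\ref{lem:gluing}, there is a structure
near $A\cup B$ which equals $\theta^*\sigma$ on a fixed neighborhood of
$A$, with $\theta$ arbitrarily close to the identity. It is $C^1$-close
to $\sigma$ on $A$. In the symplectic case it has the same periods on
$A$, since $\theta$ is homotopic to the inclusion.

After finitely many steps we obtain $\sigma'$ near $D'$, close on $D$ to
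the original structure. Since $D$ is a deformation retract of $D'$, the
class of $\sigma'$ is the required one. For the same reason, the short
homotopy over $D$ from the given formal structure to $\sigma'$ extends
to a homotopy between them near $D'$. Extend it over $X$ by the
homotopy extension property.
\end{proof}

\subsection{Crossing a critical level}

\begin{lemma}\label{lem:critical}
In the situation of \textup{(B)}, a formal structure $\mathcal F$ solved
on $K$ is homotopic to one solved on $K\cup M$, by a homotopy
arbitrarily small on $K$.
\end{lemma}
\begin{proof}
\emph{Step 1: a relation for sections of a vector bundle.}
In the symplectic case, holomorphic forms compute the cohomology of
Stein manifolds. Choose a closed holomorphic $2$-form $\omega_0$ on $X$
of class $a$, and write the structure near $K$ as $\omega_0+d\lambda$
with $\lambda$ holomorphic. Put
\[
 E=T^*X,\qquad \mathcal D(j^1\lambda)=(\omega_0+d\lambda)^m.
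\]
In the contact case, choose a holomorphic line bundle $L$ on $X$ and a
continuous isomorphism $TX/\xi\simeq L$. By Oka's theorem, we may take
the isomorphism holomorphic near $K$. Then $\xi=\ker\lambda$ for an
$L$-valued form $\lambda$ which is holomorphic near $K$. Put
\[
 E=T^*X\otimes L,\qquad
 \mathcal D(j^1\lambda)=\lambda\wedge(d\lambda)^m.
\]
In either case, the holomorphic $1$-jets inducing a given formal datum
at a point (with $\lambda$ prescribed in the contact case) form an
affine space. Hence $\mathcal F$ lifts to a section of
$\{\mathcal D\ne0\}\subset J^1E$ which equals $j^1\lambda$ near $K$.

\smallskip\noindent\emph{Step 2: convex integration on the disc.}
Use the chart in (B), and trivialize $L$ there. A $1$-jet along $M$
consists of a value $\lambda$, its derivatives in the $k$ directions of
$M$, and the transverse derivatives
$u_j=\partial\lambda/\partial z_j$, $j>k$. Regard $\mathcal D\ne0$ as
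an open first-order relation for the smooth map $(\lambda,u)$ on $M$.

Let $\ell$ be a real covector on $M$, extended complex linearly.
Changing the derivative of $\lambda$ by $\ell\otimes v$ changes the
formal value of $d\lambda$ by $\ell\wedge v$. Since
$(\ell\wedge v)^2=0$, the quantity $\mathcal D$ is a complex affine
function of $v$. Thus the relation meets each principal subspace in the
empty set, the whole subspace, or the complement of a complex affine
hyperplane. It is therefore ample.

Gromov's theorem states that a formal solution of an open ample
first-order relation, holonomic near a closed set, is homotopic relative
to that set to a genuine solution
\cite[Section~2.4]{Gro86}, \cite[Chapter~18]{EM02}. It gives a smooth
solution $(\lambda,u)$ on $M$, unchanged near $\partial M$.

\smallskip\noindent\emph{Step 3: holomorphic approximation.}
Take $\bar\partial$-flat extensions of $\lambda$ and the $u_j$ in the
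first $k$ variables, and form $\lambda+\sum_{j>k}z_ju_j$. Near
$\partial M$, this section has the same $1$-jet along $M$ as the
original holomorphic one. Join the two by a $\bar\partial$-flat cutoff.
The result satisfies the hypotheses of (C), and $\mathcal D\ne0$ along
$K\cup M$. A sufficiently close holomorphic approximant still has
$\mathcal D\ne0$ near $K\cup M$, and so defines a structure there.
In the symplectic case this structure is cohomologous to $\omega_0$.
The homotopy of Step~2, followed by the short homotopy to the
approximant, extends over $X$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:existence}]
Exhaust $X$ by regular sublevel sets $D_j$ of $\rho$, starting with
$D_0=\varnothing$, with at most one critical level between consecutive
sets. Suppose $\mathcal F_j$ is solved on $D_j$. We deform it to
$\mathcal F_{j+1}$, solved on $D_{j+1}$, by a homotopy arbitrarily small
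on $D_j$.

If there is no critical level, use Lemma~\ref{lem:noncritical}.
At a local minimum, the new component is a small ball. On it we take a
standard model with the prescribed formal value at the center.
At any other critical level, normalize the value to $0$ and choose
$c_0$ so small that $D_j\subset\{\rho\leq-c_0\}$ and
$\{\rho\leq c_0\}\subset D_{j+1}$. Lemmas~\ref{lem:noncritical}
and~\ref{lem:critical} give a formal structure solved on $K\cup M$, hence
on $\{\widetilde\rho\leq t\}$ for some small $t>0$. Apply
Lemma~\ref{lem:noncritical} to $\widetilde\rho$ to reach
$\{\rho\leq c_0\}$, and then to $\rho$ to reach $D_{j+1}$.

Choose the errors to decrease so fast that the structures converge
locally uniformly and the limit remains nondegenerate on each $D_j$.
The limit is a structure on $X$. The concatenated homotopies also
converge locally uniformly, and they join $\mathcal F_0$ to it.
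In the symplectic case, the period over any $2$-cycle eventually equals
that of $a$, so the limit has class $a$.
\end{proof}

\subsection{Threefolds and fourfolds}

\begin{proof}[Proof of Corollary~\ref{cor:low}]
A contact structure $\xi$ on a threefold gives
$\Lambda^2\xi\simeq TX/\xi$, so $c_1(X)=2c_1(TX/\xi)$. Conversely, let
$c_1(X)=2c_1(L)$. A Stein threefold has the homotopy type of a complex of
dimension at most three, on which complex vector bundles of a given rank
are determined by $c_1$. Thus $TX\simeq\xi\oplus L$ topologically, where
$\xi=L\oplus\C$ and $\Lambda^2\xi\simeq L$. This is a formal contact
structure; compare the classification in \cite{F20}. Apply
Proposition~\ref{prop:existence}.

On a fourfold, the square of a symplectic form trivializes the canonical
bundle. Conversely, if $c_1(X)=0$, the structure group of $TX$ reduces to
$SU(4)$. The quotient $SU(4)/Sp(2)\simeq S^5$ is $4$-connected, and $X$
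has the homotopy type of a complex of dimension at most four. Hence the
group reduces to $Sp(2)$, which gives a nondegenerate $(2,0)$-form.
Apply Theorem~\ref{thm:symplectic}.
\end{proof}

\section{Conjectures and further directions}\label{sec:conjectures}

For symplectic forms we have proved existence in each formal class. We
have not proved the classification up to homotopy.

\begin{conjecture}
On a Stein manifold, the inclusion of the holomorphic symplectic forms
of a fixed cohomology class into the continuous nondegenerate
$(2,0)$-forms is a weak homotopy equivalence.
\end{conjecture}

Theorem~\ref{thm:main} and Lemma~\ref{lem:moser} already provide the
convex approximation with parameters that such a proof would need.

Our method depends on exact local models. It does not apply to
structures with local invariants, such as generic distributions of
higher corank.

\begin{conjecture}
Every bracket-generating holomorphic distribution of maximal growth near
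a compact convex set in $\C^n$ can be approximated there by distributions
of the same kind on $\C^n$.
\end{conjecture}

Theorem~\ref{thm:main} confirms this for contact distributions, and for
Engel distributions by Engel's normal form.

\end{document}
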